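\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hs}{\mathcal H}
\newcommand{\Ks}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\vnotimes}{\,\overline{\otimes}\,}
\DeclareMathOperator*{\LIM}{LIM}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Near inclusions of II$_1$ factors}
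\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a II$_1$ factor with separable predual which is nearly contained in a II$_1$ factor $N$, with constant $\gamma$, embeds into an amplification of $N$ whenever $\gamma<1$. It embeds into $N$ itself when $\gamma<1/\sqrt2$, and by a map within $5\gamma$ of the inclusion when $\gamma\leq1/6$. The first range is optimal, and gives the optimal constant for the transfer of solidity and strong solidity. The last shows that such factors are isomorphic once their distance is below $1/6$. Using recent results of OpenAI, we also obtain a spatial embedding from every sufficiently tight near inclusion on a separable Hilbert space, and a linear estimate in the Kadison-Kastler conjecture for all von Neumann algebras.
\end{abstract}

\maketitle

\section{Introduction}

Kadison and Kastler \cite{KK} proposed that two von Neumann algebras whose unit balls are close in norm should be unitarily conjugate. For amenable algebras this was confirmed in the 1970s, and Christensen \cite{C80} found that a one-sided hypothesis is then enough: an amenable von Neumann algebra which is nearly contained in another algebra, with constant $\gamma<1/100$, is carried into it by a unitary within $150\gamma$ of the identity. The first nonamenable factors satisfying the conjecture were found by Cameron, Christensen, Sinclair, Smith, White and Wiggins \cite{Duke}. The same authors showed in \cite{Struct} that individual properties pass between close II$_1$ factors: property $\Gamma$ at distance below $1/190$, solidity and strong solidity below $1/3200$, uniqueness of Cartan masas below $5.7\times10^{-16}$, and tensor product decompositions below $3.3\times10^{-42}$.

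The conjecture was proved for all von Neumann algebras in a 2026 preprint of OpenAI \cite{OKK}, whose theorem asserts the existence of a tolerance without giving a value or a rate. Its one-sided version, raised in \cite{PNAS}, was disproved in \cite{ONear}: arbitrarily tight near inclusions need not be corrected by small unitaries. In those examples the larger algebra is infinite, and the smaller one does embed in it. This leaves open the one-sided problem for II$_1$ factors, and the question of whether a near inclusion always produces an embedding. We answer both here.

All algebras on a Hilbert space $\Hs$ are assumed to contain its identity. We use the following notions from \cite{KK,C80}.

\begin{definition}
For $\mathrm C^*$-algebras $M,N\subseteq\B(\Hs)$, the distance $d(M,N)$ is the Hausdorff distance between their closed unit balls. We write $M\subseteq_\gamma N$ if each $x\in M$ lies within $\gamma\|x\|$ of some element of $N$.
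\end{definition}

For von Neumann algebras, weak$^*$ compactness gives $M\subseteq_{d(M,N)}N$. Our main result assumes neither amenability nor a reverse containment.

\begin{theorem}\label{Main}
Let $M$ and $N$ be $\mathrm{II}_1$ factors on $\Hs$ with $M\subseteq_\gamma N$, and suppose that $M$ has separable predual.
\begin{enumerate}[\rm(i)]
\item If $\gamma<1$, then $M$ embeds unitally into the amplification $N^t$ for some $0<t\leq(1-\gamma^2)^{-1}$.
\item If $\gamma<1/\sqrt2$, then $M$ embeds unitally into $N$.
\item If $\gamma\leq1/6$, then there is a normal unital embedding $\theta:M\to N$ with $\|\theta(x)-x\|\leq5\gamma\|x\|$ for all $x\in M$.
\item If $\gamma=d(M,N)<1/6$, then this map $\theta$ is an isomorphism.
\end{enumerate}
\end{theorem}

Every pair of algebras satisfies $M\subseteq_1N$, so the range in (i) cannot be enlarged. We do not know the best ranges in the other parts.

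The proof has the same broad plan as the finite factor case of \cite{OKK}. A random walk on a dense subgroup of the unitary group produces a cocycle, double ergodicity produces a linear map, and this map is a Jordan homomorphism. In \cite{OKK} the factors are first put in a common standard form, which uses both containments. The cocycle is then obtained by correcting an approximate representation as in \cite{Kaz,BOT}, which needs a small constant. We avoid both steps. The cocycle is read off from a Hilbert module of sequences, and a positivity estimate, valid for every $\gamma<1$, prevents the limiting objects from vanishing. The ergodic input, Lemma \ref{Ergodic}, is a form of Kaimanovich's double ergodicity theorem \cite{Kai} in the relative version of Bader and Furman \cite{BF}; see \cite{DP} for an earlier analogue for II$_1$ factors.

Section \ref{S2} contains the random walk construction. Section \ref{S3} proves Theorem \ref{Main} and returns to the properties studied in \cite{Struct}. These two sections use no results from OpenAI's preprints. In Section \ref{S4} we combine them with \cite{OSim} to obtain spatial embeddings, and we sharpen the theorem of \cite{OKK} to a linear estimate. Section \ref{S5} records some open questions.

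\section{Random walks and covariant families}\label{S2}

We begin with a standard fact about polar decompositions.

\begin{lemma}\label{Polar}
Let $z=w|z|$ be an invertible operator and let $s>0$. If $\re\langle z\zeta,\zeta\rangle\geq s|\langle z\zeta,\zeta\rangle|$ for all vectors $\zeta$, then $\re w\geq s$. In particular, if $\|z-1\|\leq\gamma<1$, then $\re w\geq(1-\gamma^2)^{1/2}$ and $\|w-1\|\leq\sqrt2\gamma$.
\end{lemma}
\begin{proof}
For $\lambda$ in the spectrum of $w$, choose unit vectors $\zeta_k$ with $(w^*-\bar\lambda)\zeta_k\to0$. Then $\langle z\zeta_k,\zeta_k\rangle-\lambda\langle|z|\zeta_k,\zeta_k\rangle\to0$, and $\langle|z|\zeta_k,\zeta_k\rangle$ is bounded away from $0$. Thus $\re\lambda\geq s$. In the last case the numerical range of $z$ lies in the disc with centre $1$ and radius $\gamma$, so we may take $s=(1-\gamma^2)^{1/2}$.
\end{proof}

For the rest of this section, $A\subseteq\B(\Hs)$ is a separable $\mathrm C^*$-algebra, $N\subseteq\B(\Hs)$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and $A\subseteq_\gamma N$ with $\gamma<1$. Put $\kappa=(1-\gamma^2)^{1/2}$.

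Fix a countable norm dense subgroup $G$ of the unitary group of $A$. For $g\in G$, choose $y\in N$ with $\|g-y\|\leq\gamma$, and let $\varphi(g)\in N$ be the unitary in the polar decomposition of $y$. Lemma \ref{Polar}, applied to $g^*y$, gives the first of the inequalities
\begin{equation}\label{sector}
\re(g^*\varphi(g))\geq\kappa,\qquad\|\varphi(g)-\kappa g\|\leq\gamma,
\end{equation}
and the second follows from it. Only $\varphi$ will be used, so we replace $N$ by $\varphi(G)''$, which has separable predual.

Choose a symmetric probability measure $\mu$ on $G$ with full support. Let $\Omega=(G,\mu)^{\mathbb N}$ and $b_n(\omega)=\omega_1\cdots\omega_n$. For $g\in G$, define a normal endomorphism of $L^\infty(\Omega)$ by
\[
(\sigma_gf)(\omega_1,\omega_2,\dots)=f(g,\omega_1,\omega_2,\dots).
\]
We use the same symbol for its tensor products with identity maps and its extensions to $L^p$-spaces. Then $\sigma_g(b_{n+1})=gb_n$, and the mean of $f$ over the cylinder with initial letters $g_1,\dots,g_k$ is $\int\sigma_{g_k}\cdots\sigma_{g_1}f$. Fix a Banach limit $\LIM$. We apply it in the weak$^*$ sense to bounded sequences of operators or vectors, and note that it commutes with normal maps.

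Put $\cN=L^\infty(\Omega)\vnotimes N$, and let $\cS$ be the right $\cN$-module of bounded sequences $a=(a_n)$ in $\cN$, with semi-inner product $\LIM_na_n^*c_n$. Any such module can be realised by columns \cite{Pas}: there are a set $I$ and a module map $a\mapsto\hat a$ into the bounded columns over $\cN$ indexed by $I$, such that $\hat a^*\hat c=\LIM_na_n^*c_n$. Let $p$ be the supremum of the range projections of these columns, and put
\[
\cM=p(\cN\vnotimes\B(\ell^2(I)))p.
\]
In any normal representation of $\cN$ on a space $\Ks$, the vectors $\hat a\zeta$ span a dense subspace of $p(\Ks\otimes\ell^2(I))$, and
\begin{equation}\label{gram}
\Big\|\sum_j\hat a^j\zeta_j\Big\|^2=\LIM_n\Big\|\sum_ja^j_n\zeta_j\Big\|^2.
\end{equation}

We need two independent copies $\omega_-,\omega_+$ of the walk. For an object $f$ defined over $\Omega$, write $f_-$ and $f_+$ for the corresponding functions of $\omega_-$ and $\omega_+$. In formulas involving both variables, \emph{a term with index $m$ is a function of $\omega_-$ and a term with index $n$ is a function of $\omega_+$}. Put
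\[
\cL=L^\infty(\Omega\times\Omega)\vnotimes N\vnotimes\B(\ell^2(I)),\qquad\cE=p_-L^2(\cL)p_+.
\]
The product traces on $\cM$ and $\cL$ are denoted $\Tr$, and $\tau$ will include integration over any copies of $\Omega$.

By \eqref{gram} and the Cauchy-Schwarz inequality, there are a contractive column $V=pV$ over $L^\infty(\Omega)\vnotimes\B(\Hs)$ and contractions $Y(g)\in p_-\cL p_+$, for $g\in G$, determined by
\begin{equation}\label{defVY}
\hat a^*V=\LIM_na_n^*b_n^{-1},\qquad
\hat a_-^*Y(g)\hat c_+=\LIM_m\LIM_na_m^*\varphi(b_m^{-1}gb_n)c_n.
\end{equation}
Let $\xi$ be the column corresponding to the sequence $(\varphi(b_n^{-1}))_n\in\cS$, so that $\xi^*\xi=1$.

\begin{lemma}\label{Estimates}
For $g\in G$ the following hold.
\begin{enumerate}[\rm(i)]
\item $Y(g)\in\cE$ and $\|Y(g)\|_2\leq1$.
\item $\|Y(g)-\kappa V_-gV_+^*\|\leq\gamma$ and $\|Y(g)V_+-\kappa V_-g\|\leq\gamma$.
\item $\re(V_-^*Y(1)V_+)\geq\kappa$.
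\item $\re(\xi^*V)\geq\kappa$, $\|V-\kappa\xi\|\leq\gamma$ and $\|\xi-\kappa V\|\leq\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). Finite sums $Z=\sum_j\hat a^j_-(\hat c^j_+)^*$ are dense in $\cE$. With $Z_{m,n}=\sum_ja^j_m(c^j_n)^*$, the trace property gives
\begin{align*}
\|Z\|_2^2&=\LIM_m\LIM_n\|Z_{m,n}\|_2^2,\\
\Tr(Z^*Y(g))&=\LIM_m\LIM_n\tau\big(Z_{m,n}^*\varphi(b_m^{-1}gb_n)\big).
\end{align*}
Hence $|\Tr(Z^*Y(g))|\leq\|Z\|_2$, which proves (i).

(ii). By \eqref{defVY}, $\hat a_-^*V_-gV_+^*\hat c_+=\LIM_m\LIM_na_m^*b_m^{-1}gb_nc_n$. The first estimate thus follows from \eqref{sector}, \eqref{gram} and Cauchy-Schwarz.

For $k\in G$, let $f^k\in\cS$ be the sequence $(\varphi(k^{-1}gb_n)^*)_n$. Let $R_m$ be the contractive row which equals $(\hat f^k_+)^*$ on the set where $b_m(\omega_-)=k$. Then
\begin{equation}\label{rows}
R_m\hat c_+=\LIM_n\varphi(b_m^{-1}gb_n)c_n,\qquad R_mV_+=\LIM_n\varphi(b_m^{-1}gb_n)b_n^{-1}.
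\end{equation}
The first identity shows that $\hat a_-^*Y(g)=\LIM_ma_m^*R_m$. The second then gives
\[
\hat a_-^*(Y(g)V_+-\kappa V_-g)=\LIM_m\LIM_na_m^*\big(\varphi(b_m^{-1}gb_n)-\kappa b_m^{-1}gb_n\big)b_n^{-1},
\]
and the second estimate follows like the first.

(iii). For $c\in\cS$, the elements $a_m=\int R_m\hat c_+\,d\omega_+$ form a sequence $a\in\cS$. Pairing with the columns coming from $\cS$ shows that $\int Y(g)\hat c_+\,d\omega_+=\hat a$. Therefore
\[
\int V_-^*Y(g)\hat c_+\,d\omega_+=V^*\hat a=\int\Big(\LIM_mb_mR_m\Big)\hat c_+\,d\omega_+.
\]
Since $c$ is arbitrary and $\cS$ is an $L^\infty(\Omega)$-module, we have $V_-^*Y(g)=\LIM_mb_mR_m$. By \eqref{rows},
\[
V_-^*Y(1)V_+=\LIM_m\LIM_nb_m\varphi(b_m^{-1}b_n)b_n^{-1},
\]
and every term has real part at least $\kappa$ by \eqref{sector}.

(iv). We have $\xi^*V=\LIM_n\varphi(b_n^{-1})^*b_n^{-1}$, which gives the first inequality. The squares of the two norms are then at most $1-2\kappa^2+\kappa^2=\gamma^2$.
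\end{proof}

We next record the effect of inserting a letter at the start of the walk. For $a\in\cS$ and $g\in G$, put $a^{[g]}_n=\sigma_g(a_{n+1})$. The map $a\mapsto a^{[g]}$ is onto $\cS$, and it transforms inner products by $\sigma_g$. Hence there is a partial isometry $v_g\in\cN\vnotimes\B(\ell^2(I))$ with
\[
v_g\sigma_g(\hat a)=\widehat{a^{[g]}},\qquad v_g^*v_g=\sigma_g(p),\qquad v_gv_g^*=p.
\]
Define normal unital endomorphisms $\beta_g(T)=v_g\sigma_g(T)v_g^*$ of $\cM$. They satisfy $\Tr=\sum_g\mu(g)\Tr\circ\beta_g$. An element of $\cM$, or of $L^p(\cM)$, is called \emph{invariant} if every $\beta_g$ fixes it.

Writing $\sigma^\pm_g$ for $\sigma_g$ in the variable $\omega_\pm$, define
\[
\lambda_g(Z)=(v_{g^{-1}})_-\,\sigma^-_{g^{-1}}(Z),\qquad\rho_g(Z)=\sigma^+_g(Z)\,(v_g)_+^*.
\]
Each $\lambda_g$ commutes with each $\rho_k$. Both $Z\mapsto(\lambda_gZ)_g$ and $Z\mapsto(\rho_gZ)_g$ are unitaries from $\cE$ onto $L^2(G,\mu;\cE)$, because $\Omega$ is the disjoint union of the cylinders of length one and $\mu$ is symmetric. Call $F:G\to\cE$ \emph{covariant} if
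\[
\lambda_gF(x)=F(gx),\qquad\rho_gF(x)=F(xg)\qquad(g,x\in G).
\]
Applying $\sigma_g$ to \eqref{defVY} shows that $Y$ is covariant and that $\lambda_g(V_-)=V_-g$. If $F$ is covariant and $T\in\cM$ is invariant, then $T_-F$ is covariant.

\begin{lemma}\label{Ergodic}
If $F$ and $F'$ are covariant, then $F(g)F'(g)^*$ and $F(g)^*F'(g)$ are independent of $g$. The first has the form $T_-$ for an invariant $T\in L^1(\cM)$.
\end{lemma}
\begin{proof}
By polarisation we may take $F'=F$. Regard $R=|F(1)^*|$ as a square integrable function of $\omega_+$ with values in $L^2(\cM)$, and let $R_0$ be its mean. Covariance gives
\[
|F(g)^*|=\sigma^+_g(R)=\beta_{g^{-1}}(R).
\]
The mean of $R$ over the cylinder with initial letters $g_1,\dots,g_k$ is therefore $\beta_{g_1^{-1}}\cdots\beta_{g_k^{-1}}(R_0)$. Taking $k=1$, we see that $R_0$ is the $\mu$-average of the vectors $\beta_{g^{-1}}(R_0)$, while
\[
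\sum_g\mu(g)\|\beta_{g^{-1}}(R_0)\|_2^2=\|R_0\|_2^2.
\]
Their variance is zero, so $R_0$ is invariant. All cylinder means of $R$ now equal $R_0$. Thus $R=R_0$, and $|F(g)^*|=(R_0)_-$ for all $g$. Exchanging the two variables gives the statement about $F(g)^*F(g)$.
\end{proof}

So far $G$ has been used only as a group. The linear structure of $A$ enters through $V$. By a \emph{linear family} we mean a bounded linear map $S:A\to\cE$ whose restriction to $G$ is covariant.

\begin{lemma}\label{Linear}
Let $Z$ be covariant, with $Z(1)$ a bounded operator and $V_-^*Z(1)\neq0$. Then there is a linear family $S$ with $\langle Z(1),S(1)\rangle\neq0$.
\end{lemma}
\begin{proof}
Put $D=V_-^*Z(1)$. Covariance gives $\sigma^-_{g^{-1}}(D)=g^{-1}\rho_g(D)$. If $\int D\,d\omega_-$ were zero, then iterating this identity would show that $D$ has mean zero over every cylinder in $\omega_-$, forcing $D=0$. We can therefore choose $c\in\cS$ so that $D_0=\iint D\hat c_+\,d\omega_-d\omega_+$ is a nonzero operator on $\Hs$.

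The vectors $\eta\in\Hs$ for which $y\mapsto y\eta$ extends to a bounded operator $L_\eta:L^2(N)\to\Hs$ are dense. Choose such an $\eta$, and $\zeta\in\Hs$, with $\langle D_0\eta,\zeta\rangle\neq0$. For $x\in A$, applying $L_\eta^*$ entrywise to $Vx\zeta$ gives a square summable column over $L^2(\cN)$. Define a bounded linear map $S_0:A\to\cE$ by
\[
S_0(x)=(L_\eta^*Vx\zeta)_-\,\hat c_+^*.
\]
Since $L_\eta^*$ is a left $N$-module map,
\[
\lambda_gS_0(x)=S_0(gx),\qquad\langle Z(1),S_0(1)\rangle=\langle D_0\eta,\zeta\rangle\neq0.
\]

It remains to average on the right. For a bounded linear $F:A\to\cE$, define $\cT F$ by requiring that $\rho_g((\cT F)(x))=F(xg)$ for all $g\in G$. Then $\|\cT F\|\leq\|F\|$. If $F$ satisfies $\lambda_gF(x)=F(gx)$, then so does $\cT F$, and
\begin{align*}
\langle Z(1),(\cT F)(1)\rangle&=\sum_g\mu(g)\langle Z(g),F(g)\rangle\\
&=\sum_g\mu(g)\langle\lambda_gZ(1),\lambda_gF(1)\rangle=\langle Z(1),F(1)\rangle.
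\end{align*}
Put $S(x)=\LIM_k(\cT^kS_0)(x)$. This map keeps the left covariance and the nonzero pairing. Shift invariance of $\LIM$ gives $\rho_gS(x)=S(xg)$, so $S$ is a linear family.
\end{proof}

By Lemmas \ref{Estimates} and \ref{Ergodic}, there is an invariant $h\in\cM$ with
\begin{equation}\label{defh}
Y(g)Y(g)^*=h_-\quad(g\in G),\qquad0\leq h\leq1,\qquad\Tr(h)\leq1.
\end{equation}
We now obtain homomorphisms from its spectral projections.

\begin{proposition}\label{Hom}
Let $q$ be the spectral projection of $h$ for an interval bounded away from $0$. Then there are a projection $r\leq q$ in $\cM$ with $rV=qV$, and a unital $*$-homomorphism $\theta:A\to r\cM r$, such that
\begin{equation}\label{intertwine}
\theta(g)_-Y(1)=r_-Y(g),\qquad g\in G.
\end{equation}
\end{proposition}
\begin{proof}
We identify $\cM$ with $\cM_-\subseteq\cL$. The family $U(g)=qh^{-1/2}Y(g)$ is covariant and consists of partial isometries with range projection $q$. By Lemma \ref{Ergodic} they have a common initial projection, so $u(g)=U(g)U(1)^*$ is a unitary in $q\cL q$. If $e\leq q$ is an invariant projection, then the same lemma gives $U(g)^*eU(g)=U(1)^*eU(1)$, so $e$ commutes with $u(g)$. In particular $qh$ commutes with $u(g)$, whence $u(g)Y(1)=qY(g)$.

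For a linear family $S$, the element $d_S=S(g)U(g)^*\in L^2(\cM)$ is invariant and independent of $g$, and
\begin{equation}\label{dS}
d_Su(g)=S(g)U(1)^*.
\end{equation}
Its right support $r_S\leq q$ is invariant, and hence so is $r=\bigvee_Sr_S$. The covariant family $Z=(q-r)U$ satisfies
\[
\langle S(1),Z(1)\rangle=\Tr(d_S(q-r))=0
\]
for every $S$. Lemma \ref{Linear} gives $V_-^*Z(1)=0$, and so $rV=qV$.

Next we extend $g\mapsto ru(g)$ linearly. Consider a finite sum $x=\sum_it_ig_i$ with $\|x\|\leq1$, and put $y=\sum_it_iu(g_i)$. By the Russo-Dye theorem, $x$ is a norm limit of convex combinations of elements of $G$. Let $y'$ be a weak$^*$ cluster point of the corresponding convex combinations of the $u(g)$. Then $\|y'\|\leq1$, and \eqref{dS} gives $d_Sy'=S(x)U(1)^*=d_Sy$. Hence $\|r_Sy\|\leq1$. As $r_S$ commutes with $y$, it lies under the spectral projection of $|y|$ for $[0,1]$. The same is then true of $r$, so $\|ry\|\leq1$.

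There is thus a unital linear contraction $\theta:A\to r\cL r$ with $\theta(g)=ru(g)$, and it satisfies \eqref{intertwine}. It is positive and sends unitaries to unitaries. Expanding $\theta(e^{itx})^*\theta(e^{itx})=r$ to second order gives $\theta(x^2)=\theta(x)^2$ for self-adjoint $x$, so $\theta$ is a Jordan $*$-homomorphism. Let $B\subseteq r\cL r$ be the von Neumann algebra generated by $\theta(A)$. By St\o rmer's theorem \cite[Theorem 3.3]{St}, there is a central projection $z\in B$ such that $z\theta$ is multiplicative and $(r-z)\theta$ is antimultiplicative.

Covariance of $U$ gives
\begin{equation}\label{thetacov}
\sigma^+_g(\theta(x))=\theta(xg)\theta(g)^*
\end{equation}
for $x,g\in G$, and hence for all $x\in A$. Thus $\sigma^+_g$ restricts to the inner automorphism of $B$ implemented by $z+(r-z)\theta(g)$. Since $\Tr(r)<\infty$, it induces a unitary $W_g$ on $L^2(B)$. Let $E:L^2(B)\to L^2(\cM)$ be integration over $\omega_+$. We have $E=\sum_g\mu(g)EW_g$, so each vector in the range of $E^*$ is the $\mu$-average of its images under the $W_g^*$. By strict convexity it is fixed by all of them, and so $EW_g=E$.

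It follows that every cylinder mean in $\omega_+$ of an element $y\in B$ equals $Ey$. Therefore $B\subseteq\cM$, and $\sigma^+_g$ acts trivially on $B$. Now \eqref{thetacov} reads $\theta(xg)=\theta(x)\theta(g)$, so $\theta$ is multiplicative.
\end{proof}

\section{Embeddings, solidity and tensor products}\label{S3}

To return from $\cM$ to $N$, we must locate a spectral projection of $h$.

\begin{lemma}\label{Gap}
Let $0\leq h\leq1$ be an operator, let $e$ be a projection, and let $0\leq\delta<1/\sqrt2$. Suppose that $ehe\geq(1-\delta^2)e$ and $(1-e)h(1-e)\leq\delta^2$. Then the spectral projection $q$ of $h$ for $(1/2,1]$ satisfies $\|q-e\|\leq\delta$.
\end{lemma}
\begin{proof}
The contraction $z=(2e-1)(2h-1)$ has $\re z\geq1-2\delta^2>0$. It is therefore invertible, with polar part $w=(2e-1)(2q-1)$. Lemma \ref{Polar} gives $\re w\geq1-2\delta^2$, so $4\|q-e\|^2=\|w-1\|^2\leq4\delta^2$.
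\end{proof}

We prove the embedding results first for $\mathrm C^*$-algebras.

\begin{theorem}\label{Cstar}
Let $A\subseteq\B(\Hs)$ be a separable $\mathrm C^*$-algebra, let $N\subseteq\B(\Hs)$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and suppose that $A\subseteq_\gamma N$.
\begin{enumerate}[\rm(i)]
\item If $\gamma<1$, then there is a unital $*$-homomorphism from $A$ into $f(N\vnotimes\B(\ell^2))f$ for some nonzero projection $f$ of trace at most $(1-\gamma^2)^{-1}$.
\item If $\gamma<1/\sqrt2$, then there is a unital $*$-homomorphism $\theta:A\to N$.
\item If $\gamma\leq1/6$, then $\theta$ can be chosen with $\|\theta(x)-x\|\leq5\gamma\|x\|$ for all $x\in A$.
\end{enumerate}
\end{theorem}
\begin{proof}
We keep the notation of Section \ref{S2}. Lemma \ref{Estimates}(iii) and \eqref{defh} give
\begin{equation}\label{lower}
\|h^{1/2}V\zeta\|\geq\kappa\|\zeta\|\geq\kappa\|V\zeta\|,\qquad\zeta\in L^2(\Omega;\Hs).
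\end{equation}

(i). Let $q$ be the spectral projection of $h$ for $[\kappa^2,1]$. Then $\Tr(q)\leq\kappa^{-2}$, and $qV$ is injective by \eqref{lower}. Take $r$ and $\theta$ from Proposition \ref{Hom}. Having finite trace, $r$ involves only countably many indices of $I$, so we may regard $r$ and the $\theta(x)$ as functions from $\Omega$ to $N\vnotimes\B(\ell^2)$. Since $rV=qV$ is injective, $r(\omega)\neq0$ almost everywhere. Since $A$ is separable, evaluation on a countable dense $*$-subalgebra over $\mathbb Q(i)$ gives, for almost every $\omega$, a unital $*$-homomorphism from $A$ into the corner defined by $r(\omega)$. Choose such an $\omega$ for which $r(\omega)$ has trace at most $\kappa^{-2}$.

(ii). Let $e$ be the range projection of $V$. Then $ehe\geq\kappa^2e$ by \eqref{lower}. Lemma \ref{Estimates}(ii) gives $\|(1-e_-)Y(1)\|\leq\gamma$, so $(1-e)h(1-e)\leq\gamma^2$. By Lemma \ref{Gap}, the spectral projection $q$ of $h$ for $(1/2,1]$ satisfies $\|q-e\|\leq\gamma$. Take $r$ and $\theta$ from Proposition \ref{Hom} for this $q$. Since $e(q-r)=0$, we have $q-r=(q-e)(q-r)$, and hence $r=q$.

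Lemma \ref{Estimates}(iv) gives $\|(1-e)\xi\|\leq\gamma$ and
\[
\|(1-\xi\xi^*)V\zeta\|^2\leq\|V\zeta\|^2-\kappa^2\|\zeta\|^2\leq\gamma^2\|V\zeta\|^2.
\]
Thus $\|e-\xi\xi^*\|\leq\gamma$. By the triangle inequality for angles, every nonzero vector in the range of either $q$ or $\xi$ makes an angle of at most $2\arcsin\gamma<\pi/2$ with the other range. In the polar decomposition $q\xi=w|q\xi|$, the column $w$ over $\cN$ therefore satisfies
\[
w^*w=1,\qquad ww^*=q,\qquad1-2\gamma^2\leq|q\xi|\leq1.
\]
Then $\Theta=w^*\theta(\cdot)w$ is a unital $*$-homomorphism from $A$ to $\cN$. Evaluating at almost any point of $\Omega$ proves (ii).

(iii). Put $W=w^*V$ and $T(g)=w_-^*Y(g)V_+$. By \eqref{intertwine} we have $\Theta(g)_-T(1)=T(g)$, and by Lemma \ref{Estimates}(ii) we have $\|T(g)-\kappa W_-g\|\leq\gamma$. Hence
\[
\|\Theta(g)W-Wg\|\leq2\gamma/\kappa.
\]
Since $w^*\xi=|q\xi|$, Lemma \ref{Estimates}(iv) gives $\|W-1\|\leq\gamma+1-\kappa(1-2\gamma^2)$. For $\gamma\leq1/6$ we have $2/\kappa\leq2.03$ and $1-\kappa\leq0.51\gamma^2$, so
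\[
\|\Theta(g)-g\|\leq2\gamma/\kappa+2\|W-1\|\leq4.03\gamma+5.02\gamma^2\leq5\gamma.
\]
The cylinder means of $\Theta(g)$ lie in the weak$^*$ closed set $\{y\in N:\|y-g\|\leq5\gamma\}$. By martingale convergence, so does $\Theta(g)(\omega)$ for almost every $\omega$. Evaluate at a point where this holds for all $g\in G$, and apply the Russo-Dye theorem.
\end{proof}

\begin{remark}\label{Normal}
Let $A$ be a weakly dense $\mathrm C^*$-subalgebra of a von Neumann algebra $M$. A unital $*$-homomorphism $\theta:A\to N$ with $\|\theta(x)-x\|\leq\varepsilon\|x\|$, where $\varepsilon<1$, extends to a normal embedding of $M$ with the same estimate. Indeed, by Kaplansky's density theorem, the normal extensions of $\theta$ and of the inclusion to $A^{**}$ differ by at most $\varepsilon$. They therefore annihilate the same projections and have the same kernel. In particular, Theorem \ref{Cstar}(iii) gives a normal embedding for any von Neumann algebra $M\subseteq_\gamma N$ with separable predual.
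\end{remark}

\begin{proof}[Proof of Theorem \ref{Main}]
By Dixmier's approximation theorem, each $x\in M$ can be averaged in norm to $\tau_M(x)1$ using countably many unitaries. Repeatedly adjoining such unitaries produces a separable weakly dense $\mathrm C^*$-subalgebra $A\subseteq M$ with a unique tracial state. A unital $*$-homomorphism from $A$ into a II$_1$ factor preserves the trace, and so extends to a normal embedding of $M$. Parts (i) and (ii) now follow from Theorem \ref{Cstar}, and (iii) from Remark \ref{Normal}.

In (iv), every element of the unit ball of $N$ is within $6\gamma<1$ of the closed subspace $\theta(M)\subseteq N$. Riesz's lemma gives $\theta(M)=N$.
\end{proof}

Separability can be removed from the last two parts at some cost in the constants. The argument uses Christensen's method of averaging the Jones projection \cite{C79}.

\begin{proposition}\label{Nonsep}
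Let $M\subseteq_\gamma N$ be von Neumann algebras, where $N$ has a faithful normal tracial state and $\gamma\leq1/25$. Then there is a normal unital embedding $\theta:M\to N$ with $\|\theta(x)-x\|\leq10\gamma\|x\|$. It is an isomorphism if $d(M,N)\leq1/25$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{Cstar}(iii) to each separable $\mathrm C^*$-subalgebra of $M$. Along a cofinal ultrafilter $\mathcal U$, the resulting maps define a $*$-homomorphism $\pi$ from $M$ into the tracial ultrapower $N^{\mathcal U}$. Their pointwise weak$^*$ limit is $E_N\circ\pi$, so $\|E_N(\pi(x))-x\|\leq5\gamma\|x\|$. Moreover, for each unitary $u\in M$, the element $\pi(u)$ is within $\delta=6\gamma$ of $N$.

Let $e=e_N$ be the Jones projection, so that $\|[\pi(u),e]\|\leq\delta$. The weakly closed convex hull of the $\pi(u)e\pi(u)^*$ in the basic construction has a unique element $h$ of least $2$-norm. This element commutes with $\pi(M)$ and satisfies the hypotheses of Lemma \ref{Gap}. We obtain a projection $q$ commuting with $\pi(M)$ with $\|q-e\|\leq\delta$. Write $qe=w|qe|$, and define a unital $*$-homomorphism $\theta:M\to N$ by $\theta(x)e=w^*\pi(x)w$. Then
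\[
E_N(\pi(x))e=|qe|\,\theta(x)\,|qe|+e(1-q)\pi(x)(1-q)e,
\]
so $\|E_N\circ\pi-\theta\|\leq3\delta^2\leq5\gamma$. Remark \ref{Normal} and Riesz's lemma complete the proof.
\end{proof}

We turn to the properties considered in \cite{Struct}. A II$_1$ factor is \emph{solid} if its diffuse subalgebras have amenable relative commutants \cite{Oz}. It is \emph{strongly solid} if the normalisers of each diffuse amenable subalgebra generate an amenable algebra \cite{OP}.

\begin{corollary}\label{Solid}
Let $M$ and $N$ be $\mathrm{II}_1$ factors with $M\subseteq_\gamma N$ for some $\gamma<1$. If $N$ is solid, or strongly solid, then $M$ has the same property. In particular, both properties transfer in both directions when $d(M,N)<1$.
\end{corollary}
\begin{proof}
A failure of either property is already present in a subfactor with separable predual, so we may assume that $M$ has separable predual. Both properties pass to subfactors, and also to amplifications \cite[Proposition 5.2]{Hou}. Apply Theorem \ref{Main}(i).
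\end{proof}

The constant is optimal, since $L\mathbb F_2$ is strongly solid \cite{OP}, its tensor square is not solid, and any two algebras on the same space are at distance at most $1$.

For factors with separable preduals, Theorem \ref{Main}(iv) transfers every isomorphism invariant at distance below $1/6$. This includes property $\Gamma$, uniqueness of Cartan masas, property (T), and the fundamental and outer automorphism groups. It also improves the estimates $284\gamma$ and $601\gamma$ of \cite{Struct} for tensor factors. As there, $d_{cb}(P,Q)=\sup_nd(P\otimes\mathbb M_n,Q\otimes\mathbb M_n)$.

\begin{corollary}\label{Tensor}
Let $M$ and $N$ be $\mathrm{II}_1$ factors with separable preduals and $\gamma=d(M,N)<1/6$. If $M$ is generated by commuting $\mathrm{II}_1$ factors $P_1$ and $P_2$, then $N$ is generated by commuting factors $Q_i\cong P_i$ with $d(P_i,Q_i)\leq5\gamma$ and $d_{cb}(P_i,Q_i)\leq34\gamma$.
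\end{corollary}
\begin{proof}
Put $Q_i=\theta(P_i)$, with $\theta$ as in Theorem \ref{Main}(iv). Only the last estimate needs proof, and for this we follow \cite{Struct} in borrowing matrices from the other factor. Let $F\subseteq P_2$ be a unital copy of $\mathbb M_n$. The Haar average of $v\theta(v)^*$ over the unitaries $v\in F$ is within $5\gamma$ of $1$. Its polar part $u$ satisfies $\|u-1\|\leq5\sqrt2\gamma$, and $\theta'=\Ad u\circ\theta$ fixes $F$ pointwise.

Since $P_1$ and $\theta'(P_1)$ commute with $F$, the $n$-th amplification of $(\theta'-\mathrm{id})|_{P_1}$ has norm at most $\|\theta'-\mathrm{id}\|\leq5\gamma+2\|u-1\|$. The corresponding norm for $\theta$ is thus at most $5\gamma+4\|u-1\|\leq34\gamma$. The argument for $P_2$ is symmetric.
\end{proof}

\section{Spatial embeddings}\label{S4}

Implementing the maps of Section \ref{S3} by unitaries is an instance of Kadison's similarity problem. In this section we rely on the following two results of OpenAI. Part (i) is the universal hyperreflexivity statement of \cite{OSim} applied to $P'$, and part (ii) is the main theorem of \cite{OKK}.

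\begin{theorem}[OpenAI]\label{External}\leavevmode
\begin{enumerate}[\rm(i)]
\item There is an absolute constant $K$ such that, for every von Neumann algebra $P\subseteq\B(\Hs)$ and every $T\in\B(\Hs)$,
\[
\operatorname{dist}(T,P')\leq K\sup\{\|Tx-xT\|:x\in P,\ \|x\|\leq1\}.
\]
\item For every $\varepsilon>0$ there is $\delta>0$ such that any two von Neumann algebras with $d(M,N)<\delta$ satisfy $uMu^*=N$ for a unitary $u$ with $\|u-1\|<\varepsilon$.
\end{enumerate}
\end{theorem}

Part (i) has two standard consequences. First, $M\subseteq_\gamma N$ implies $N'\subseteq_{2K\gamma}M'$. Secondly, a normal unital $*$-homomorphism $\theta:M\to\B(\Hs)$ within $\varepsilon<1/K$ of the inclusion equals $\Ad u$ for a unitary with $\|u-1\|\leq\sqrt2K\varepsilon$. To see this, apply (i) to the algebra $\{x\oplus\theta(x):x\in M\}$ and an off-diagonal matrix unit. This gives an intertwiner within $K\varepsilon$ of $1$, whose polar part is the required unitary.

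\begin{theorem}\label{Spatial}
There are absolute constants $\gamma_0>0$ and $C$ with the following property. Let $M\subseteq_\gamma N$ be von Neumann algebras on a separable Hilbert space, with $\gamma\leq\gamma_0$. Then there is a unitary $u$ with $uMu^*\subseteq N$. If $N$ or $M'$ is finite, then $u$ can be chosen with $\|u-1\|\leq C\gamma$.
\end{theorem}
\begin{proof}
If $N$ is finite, implement the embedding given by Theorem \ref{Cstar}(iii) and Remark \ref{Normal}. If $M'$ is finite, apply the first case to $N'\subseteq_{2K\gamma}M'$ and take commutants.

In the general case we twice use the fact that a projection close to a von Neumann algebra can be moved into it by a small unitary. Each use multiplies $\gamma$ by at most an absolute constant.

Let $z\in M\cap M'$ be the projection for which $M'z$ is finite and $M'(1-z)$ is properly infinite. After a small conjugation, $z\in N$. Then $Mz$ is nearly contained in $zNz$ and has finite commutant on $z\Hs$, so it can be conjugated into $zNz$. Passing to $(1-z)\Hs$, we may assume that $M'$ is properly infinite.

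Let $f\in N\cap N'$ be the projection for which $Nf$ is finite and $N(1-f)$ is properly infinite. We may assume that $f\neq1$. As $N'$ is nearly contained in $M'$, a small conjugation arranges that $f\in M'$. The finite case, applied to $Mf$ and $Nf$, gives a normal unital $*$-homomorphism $\theta_1:M\to Nf$.

The algebra $N(1-f)$ contains a unital copy of $\B(\Hs)\vnotimes\B(\ell^2)$. This gives a normal unital embedding $\theta_2:M\to N(1-f)$ whose image has properly infinite commutant on $(1-f)\Hs$. Since $\theta_2$ is faithful, the image of $\theta=\theta_1\oplus\theta_2:M\to N$ also has properly infinite commutant. Faithful normal representations on separable spaces with properly infinite commutants are unitarily equivalent \cite[Proposition V.3.1]{Tak}. Hence $\theta=\Ad u$ for a unitary $u$.
\end{proof}

The examples of \cite{ONear} show that the norm estimate fails without a finiteness hypothesis. For two-sided perturbations it holds in complete generality. The proof below magnifies a conjugating unitary by taking powers, as in the classical arguments about groups without small subgroups.

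\begin{theorem}\label{Lipschitz}
There is an absolute constant $C$ such that any two von Neumann algebras on a Hilbert space with $d(M,N)<1/C$ satisfy $uMu^*=N$ for a unitary $u$ with $\|u-1\|\leq C\,d(M,N)$.
\end{theorem}
\begin{proof}
By Theorem \ref{External}(ii), there is $\delta>0$ such that algebras at distance below $\delta$ are conjugate by some $e^{ia}$ with $a=a^*$ and $\|a\|\leq1/100$. We show that $C=1/\delta$ works. Let $0<\gamma=d(M,N)<\delta$, and call a self-adjoint $h$ \emph{admissible} if $\|h\|\leq1/100$ and $e^{ih}Me^{-ih}=N$. Admissible operators exist. It suffices to show that an admissible $h$ with $\|h\|>\gamma/\delta$ can be replaced by one of at most half its norm.

Choose $k\in\mathbb N$ with $1/10\leq k\|h\|\leq11/100$. The triangle inequality gives
\[
d(M,e^{ikh}Me^{-ikh})\leq k\gamma<\delta.
\]
There is therefore $a=a^*$ with $\|a\|\leq1/100$ such that $v=e^{-ia}e^{ikh}$ normalises $M$. The unitaries $v$ and $e^{ikh}$ are within $12/100$ of $1$ and within $1/100$ of each other. The power series for the logarithm thus gives $v=e^{ib}$, with $b=b^*$ and $\|b-kh\|\leq1/80$.

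The map $i\ad b=\log(\Ad v)$ is a norm convergent power series in $\Ad v-\mathrm{id}$, so it leaves $M$ invariant. Hence $e^{-ib/k}$ normalises $M$, and $u'=e^{ih}e^{-ib/k}$ conjugates $M$ onto $N$. Moreover,
\[
\|u'-1\|\leq\|h-b/k\|\leq\frac1{80k}\leq\frac{\|h\|}8.
\]
So $-i\log u'$ is admissible and has norm at most $\|h\|/2$.
\end{proof}

The linear rate is optimal, because $d(M,uMu^*)\leq2\|u-1\|$.

\section{Open questions}\label{S5}

Theorem \ref{Main} covers the full range $\gamma<1$ only up to amplification. We have not been able to settle the following questions.

\begin{enumerate}
\item Are II$_1$ factors with $d(M,N)<1$ always isomorphic? Can one take $t=1$ in Theorem \ref{Main}(i)?
\item When $d(M,N)<1$, can the embedding in Theorem \ref{Main}(i) be chosen with finite index? This would give the optimal constant for property $\Gamma$.
\item Is there a numerical threshold comparable to $1/6$ for isomorphism of type III factors?
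\end{enumerate}

\end{document}
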